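# Abundance and the characterization of Abelian varieties for large local systems in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a normal projective variety in characteristic $p>0$ with a generically large $\ell$-adic local system has non-negative Kodaira dimension. After an explicit étale cover, the generic fiber of its Iitaka fibration is birational to a torsor under an Abelian variety. This characterizes Abelian varieties and gives abundance for this class, in all dimensions and for all $p$.

## 1. Introduction

In [Kaw], Kawamata showed that a smooth complex projective variety of maximal Albanese dimension and Kodaira dimension zero is birational to an Abelian variety. Effective versions are due to Enriques for surfaces and to Chen–Hacon [CH] in general. In positive characteristic, Kawamata's statement was proved by Hacon–Patakfalvi–Zhang [HPZ], and Baudin–Martin [BM] found the sharp form of Enriques' criterion.

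Kollár [Kol] proposed that such results should depend only on the size of the fundamental group. A representation of $\pi_1(X)$ is *generically large* if it has infinite image on the normalization of every curve through a very general point. Maximal Albanese dimension corresponds to Abelian monodromy. Over $\mathbb C$, the linear case of Kollár's program was developed using harmonic maps and Hodge theory [Zuo, CCE, CDY]. We establish it in positive characteristic, where these tools are missing and inseparable maps can change the Kodaira dimension without changing $\pi_1$.

**Theorem 1.1.** *Let $X$ be a normal projective variety over an uncountable algebraically closed field of characteristic $p>0$. Let $\ell$ be a prime, possibly equal to $p$, and let $\rho\colon\pi_1^{\text{ét}}(X)\to \mathrm{GL}_r(\mathbb Z_\ell)$ be continuous and generically large. Then $\kappa(X)\ge0$. If $\rho$ is trivial modulo $2\ell$, then the generic fiber of the Iitaka fibration of $X$ is birational to a torsor under an Abelian variety.*

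The congruence always holds on a finite étale cover. The representation need not be semisimple, arithmetic or of geometric origin. Over the same ground field, we deduce three consequences.

**Corollary 1.2.** *A smooth projective variety $X$ is birational to an Abelian variety if and only if $\kappa(X)\le 0$ and $X$ has a generically large $\ell$-adic representation that is trivial modulo $2\ell$. Without the congruence, these conditions characterize the varieties with a finite étale cover birational to an Abelian variety.*

**Corollary 1.3** (Abundance)**.** *A smooth projective variety with a generically large $\ell$-adic representation satisfies $\kappa(X)=\kappa_\sigma(X)\ge0$.*

**Corollary 1.4.** *A normal projective variety with a generically large $\ell$-adic representation whose image has semisimple Zariski closure is of general type.*

Kollár also predicted that the base of the Iitaka fibration becomes of general type on an étale cover. This fails in every positive characteristic (Section 8). We do not treat non-linear fundamental groups, and we give no bound on the plurigenera involved.

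The main step, Theorem 4.4, is an algebraic counterpart of the Margulis lemma. If $K_X$ is not big, we construct polarized varieties whose canonical class is negligible, and we show that those of smallest dimension have Abelian monodromy. The idea of comparing the generic rank of a Frobenius evaluation map on a square with its rank along the diagonal comes from the proof of non-vanishing in characteristic zero in [OAI]. The gap argument for base loci goes back to [EKL], and Frobenius jets to [MS]. The differentiation lemma of [EKL] is not available in characteristic $p$. We replace it by determinants of sections on étale covers and by Kneser's theorem for field extensions.

## 2. Preliminaries

We use the following conventions.

- The field $k$ is as in Theorem 1.1, and $q$ is a power of $p$.
- $X$ is a normal projective variety, defined over a countable algebraically closed field $k_0\subset k$. A closed point is *generic* if it lies on no proper $k_0$-subvariety. All generic points are conjugate under $\mathrm{Aut}(k/k_0)$.
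- $\kappa(X)$ is the Iitaka dimension of the Weil divisor $K_X$. It is invariant under étale covers. It does not increase on a *model*, that is, a normal projective variety with a birational morphism to $X$.
- From now on, $\rho\colon\pi_1(X)\to\Pi$ is a generically large surjection onto a compact $\ell$-adic Lie group. Such groups are stable under closed subgroups, quotients and extensions. Each has an open torsion-free pro-$\ell$ subgroup, and a uniform bound for the number of generators of its closed subgroups [DDMS].
- For $W\to X$, the *monodromy* $\rho(W)$ is the image of $\pi_1(W^\nu)$, where $W^\nu$ is the normalization. A *cover* of a normal $W$ is the étale cover given by an open subgroup of $\rho(W)$. A point is *large* if all curves through it have infinite monodromy. Generic points of $X$ are large.
- A *fibration* is a dominant map $X\dashrightarrow S$ with $k(S)$ algebraically closed in $k(X)$. It is *almost proper* if it restricts to a proper morphism between dense open sets. It is *Abelian* if its generic fiber is birational to a torsor under an Abelian variety.

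Let $P$ be an ample line bundle on an $n$-dimensional projective variety $W$. We also write $P$ for its pullbacks and for $P\boxtimes\dots\boxtimes P$. For smooth points $x,y$, and with $D$ running through the effective divisors $D\sim_{\mathbb Q}P$, put
$$v(W)=(P^n)^{1/n},\qquad \mu(W,x)=\sup_D\operatorname{mult}_xD,\qquad \sigma(x,y)=\sup_{D\not\ni y}\operatorname{mult}_xD.$$
The Seshadri constant $\epsilon(W,x)$ attains its maximum $\epsilon(W)$ at generic points and does not decrease under étale covers. We have $v(V)\ge\epsilon(W,x)$ for every positive-dimensional subvariety $V\ni x$. If $t\,\epsilon(W,x)>n$ and $q\gg0$, then $H^0(aP)\to\mathcal O_x/\mathfrak m_x^{[q]}$ is surjective for all $a\ge qt$. See [Laz, §5.1].

**Lemma 2.1.** *Let $V\to X$ be a morphism from a normal projective variety whose image contains a generic point $x$. Then $\rho(V)$ has open normalizer in $\Pi$. It is normal if $V$ is the normalization of a subvariety that is smooth at $x$ and invariant under $\mathrm{Aut}(k/k_0(x))$.*

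*Proof.* The morphism and a point over $x$ are defined over a finitely generated extension $K/k_0(x)$, which can be taken purely inseparable in the second case. The group $\pi_1(V)$ is normal in $\pi_1(V_K)$. The image of $\pi_1(V_K)$ in $\pi_1(X)$ contains that of $\mathrm{Gal}_K$. The latter is open, and it is everything in the second case. ∎

Next we recall the Shafarevich map of Campana [Cam] and Kollár [Kol], with a proof valid in characteristic $p$.

**Lemma 2.2.** *Let $\bar\Pi$ be a quotient of $\Pi$. There is an almost proper fibration $X\dashrightarrow T$ over $k_0$ whose fiber $F$ through a generic point has finite monodromy in $\bar\Pi$ and contains every subvariety that meets $F$ and has finite monodromy in $\bar\Pi$.*

*Proof.* Choose $F$ of maximal dimension among the subvarieties with finite monodromy through a generic point $x$. Let $\mathcal U\to T$ be the universal family over the $k_0$-closure of its Hilbert point $t$, and let $e\colon\mathcal U\to X$ be the evaluation map.

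A curve in $\mathcal U$ with finite monodromy that meets $\mathcal U_t$ lies in $\mathcal U_t$. Otherwise it is a multisection of the family over a curve through $t$. Up to finite index, the monodromy of this family is generated by that of the multisection and the normal subgroup coming from the geometric generic fiber. So it is finite, contradicting maximality.

In particular, $e$ is quasi-finite along $\mathcal U_t$. No second member passes through $x$, since its preimage would contain a forbidden curve through $(t,x)$. As $X$ is normal, $e$ is therefore a universal homeomorphism over a neighborhood of $F$. Its inverse, composed with a power of Frobenius, gives the fibration after Stein factorization. ∎

**Lemma 2.3.** *Let $W$ be normal and projective, with $\rho(W)$ Abelian and torsion-free. There is a morphism $a_W\colon W\to A_W$ to an Abelian variety generated by the image, such that $\rho$ factors through $\pi_1(A_W)$ and every curve in $A_W$ has infinite monodromy. It is functorial up to translation and contracts exactly the curves with finite monodromy.*

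*Proof.* We have $H^1(W,\mathbb Z/\ell^i)=\mathrm{Hom}(\mu_{\ell^i},\mathrm{Pic}_W)$, also for $\ell=p$. Hence every homomorphism $\pi_1(W)\to\mathbb Z_\ell$ factors uniquely through $\pi_1(\mathrm{Alb}\,W)$. Divide $\mathrm{Alb}\,W$ by the largest Abelian subvariety with trivial monodromy. A curve has finite monodromy only if the Abelian subvariety it generates does, and all assertions follow. ∎

We will use the following known results.

**Theorem 2.4.** *Let $Y$ be a normal projective variety over a field $K=H^0(Y,\mathcal O_Y)$ of characteristic $p$, and let $W=(Y_{\bar K})_{\rm red}^\nu$.*

1. [Tan], [JW, Theorem 1.1] *We have $K_Y|_W\sim K_W+E$ with $E\ge0$.*
2. [Bau, Theorem C] *If $W$ has maximal Albanese dimension, then $H^0(W,K_W)\ne0$.*
3. [CWZ, Proposition 2.19], based on [EP]. *If $Y$ has maximal Albanese dimension and $K_Y\sim_{\mathbb Q}0$, then $Y$ is a torsor under an Abelian variety.*

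**Lemma 2.5.** *Let $X\dashrightarrow S$ be an almost proper fibration over $k_0$, and let $W$ be the normalized reduced fiber over a generic point. Suppose that $\rho(W)$ is Abelian and torsion-free, and that $K_X|_W$ is linearly equivalent to an effective $a_W$-exceptional divisor. Then the fibration is Abelian.*

*Proof.* Let $X_\eta$ be the generic fiber over $k_0(S)$. The map $W\to X_\eta\otimes k$ is a universal homeomorphism, and the set of curves contracted by $a_W$ is Galois invariant. So the norm of the pullback of an ample bundle on $A_W$ defines a birational contraction $X_\eta\to Y$ of these curves, and $K_Y\sim_{\mathbb Q}0$.

After composition with a power of Frobenius, $a_W$ descends to a finite morphism on $Y\otimes k$. Albanese maps commute with field extensions [LS], so Theorem 2.4(3) applies. ∎

Over $\mathbb C$, results of the following kind are due to Di Cerbo–Di Cerbo [DD].

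**Lemma 2.6.** *Let $x$ be a smooth large point of $(W,P)$. The Seshadri constants at the points over $x$ are unbounded on the Galois covers of $W$.*

*Proof.* Take a cofinal tower $(W_i,x_i)$ of Galois covers with $W_0=W$. Suppose that there are curves $\gamma_i\ni x_i$ with $P\cdot\gamma_i\le s\operatorname{mult}_{x_i}\gamma_i$ for a fixed integer $s$. Fix a non-principal ultrafilter. Let $V_j\subset W_j$ be the smallest closed set containing the image of $\gamma_i$ for almost all $i$.

The $V_j$ are irreducible of a fixed dimension $e>0$, and each is a component of the preimage of $V_0\ni x$. Hence $\operatorname{mult}_{x_j}V_j$ is bounded, while $P^e\cdot V_j\to\infty$ by largeness. For large $j$ and $m$, there is thus a non-zero section of $mP|_{V_j}$ in $\mathfrak m_{x_j}^{(s+1)m}$. It vanishes on the image of almost every $\gamma_i$, contradicting the minimality of $V_j$. ∎

## 3. Frobenius Wronskians

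Let $(W,P)$ be a normal polarized variety of dimension $n$ with a representation of $\pi_1(W)$. Let $\mathrm{Fr}$ be the $q$-power Frobenius and let $0<t\in\mathbb Z[1/p]$. On the smooth locus, $q^n$ sections of $qtP$ give a map $\mathcal O^{q^n}\to\mathrm{Fr}_*\mathcal O(qtP)$ between bundles of the same rank. If its determinant is non-zero, we call $D=q^{-n}\operatorname{div}(\det)$ a *Wronskian of level $t$*. Duality for Frobenius gives
$$D\sim_{\mathbb Q}tP+\tfrac{q-1}{2q}K_W.\tag{W}$$
If the sections span a subspace of codimension $h$ in $\mathcal O_x/\mathfrak m_x^{[q]}$, then $\operatorname{mult}_xD\ge h/q^n$. If $h=0$, then $x\notin D$.

**Definition 3.1.** Let $W^\circ$ be the complement of countably many proper subvarieties, consisting of smooth large points. Let $C\ge1$ be an integer and $\delta>0$. We call $W$ *$(C,\delta)$-flat along $W^\circ$* if the following holds on every cover of $W$, for all $t\ge\delta$ and $q\gg0$. For each Wronskian $D$ of level $t$, there is an effective $D^*\sim_{\mathbb Q}CtP$ that agrees with $D$ near every point over $W^\circ$.

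Thus flatness says that the canonical term in (W) can be absorbed. Its first consequence is our substitute for differentiation.

**Lemma 3.2.** *Let $W$ be $(C,\delta)$-flat, let $x,y\in W^\circ$, and let $R>0$ satisfy $8nC\,\sigma(x,y)\le R\le1/\delta$. If $0\le D\sim_{\mathbb Q}P$ and $\operatorname{mult}_xD\ge R$, then $\operatorname{mult}_yD\ge R/4n$.*

*Proof.* Suppose not. Choose $t$ with $n/R<t<2n/R$. Write $D=\frac1m\operatorname{div}(g)$ and put $f=g^{\lfloor qt/m\rfloor}$. For $q\gg0$ we have $f\in\mathfrak m_x^{nq}\subset\mathfrak m_x^{[q]}$ and $\operatorname{ord}_yf<q/2$. By Weierstrass preparation, the ideal $(f)\subset\mathcal O_y/\mathfrak m_y^{[q]}$ has colength less than $q^n/2$.

By Lemma 2.6, there is a Galois cover with Seshadri constant greater than $n/t$ over $y$. On it, take $\lceil q^n/2\rceil$ general sections of $2qtP$ divisible by $f$, and complete them by general sections to a total of $q^n$. They form a basis of $\mathcal O/\mathfrak m^{[q]}$ at every point over $y$. Their Wronskian therefore avoids these points and has multiplicity at least $1/2$ at every point over $x$.

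Push the associated $D^*\sim_{\mathbb Q}2CtP$ down to $W$ and divide by the degree of the cover. This gives $\sigma(x,y)\ge1/(4Ct)>R/(8nC)$, a contradiction. ∎

We call a subvariety $\Gamma\subsetneq W$ meeting $W^\circ$ *$R$-isolated* if it is a component of an intersection of effective divisors $D_i\sim_{\mathbb Q}P$ with $\operatorname{mult}_\Gamma D_i\ge R$. For $e=\dim\Gamma$, Bézout's theorem gives
$$R^{n-e}\,(P^e\cdot\Gamma)\le P^n.\tag{B}$$
A curve through a general point of $\Gamma$ either lies in $\Gamma$ or meets some $D_i$ properly. Hence
$$\epsilon(W)\ge\min\{R,\epsilon(\Gamma^\nu)\}.\tag{S}$$
The components of the preimage of $\Gamma$ in a cover are again $R$-isolated.

**Lemma 3.3.** *Suppose that $W^j$ is $(C_j,\delta)$-flat along $(W^\circ)^j$ for all $j\ge1$. Let $\Gamma$ be $R$-isolated, with $R\le1/\delta$ and $e>0$. There is a set $\Gamma^\circ\subset W^\circ$ such that $(\Gamma^\nu)^j$ is $((jn+1)C_j,1/R)$-flat along $(\Gamma^\circ)^j$ for all $j$.*

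*Proof.* Let $(\mathcal O,I)$ be the regular local ring of $W$ along $\Gamma$, of dimension $c=n-e$. There are sections $g_i\in H^0(aP)$ of order at least $aR$ that generate an $I$-primary ideal $J$. Choose sections $b_1,\dots,b_h$ of a multiple of $P$ such that the ideals $J+(b_i,\dots,b_h)$ give a composition series of $\mathcal O/J$.

Order the products $g^\alpha b_i$ by $|\alpha|$, then by $\alpha$, then by $i$. The ideals generated by final segments have successive quotients of length at most one. Moreover $g^\alpha\in I^{[q]}$ once $|\alpha|aR\ge cq$. So there are sections $f_1,\dots,f_{q^c}$ of degree at most $cq/R+O(1)$ whose final segments generate a composition series of $\mathcal O/I^{[q]}$.

Let $t\ge1/R$ and $q\gg0$. Multiplying by sections that are non-zero on $\Gamma$, we may assume that all $f_i$ have degree $nqt$. We may also assume that they have a common factor whose restriction to $\Gamma$ is a non-zero element of the conductor. There is a dense open set of $\Gamma$ on which this factor is a unit, $\Gamma$ and $W$ are smooth, and the $f_i$ filter $\mathcal O_W/I_\Gamma^{[q]}$ with quotients $\mathcal O_\Gamma$. Let $\Gamma^\circ$ be the intersection of $W^\circ$ with these open sets, for all $(t,q)$. We also remove from it the other components of $\bigcap D_i$.

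Every cover $\Gamma'$ of $\Gamma^\nu$ is induced by a cover $W'$ of $W$. Let $s_1,\dots,s_{q^e}\in H^0(\Gamma',qtP)$ have Wronskian $D$. After multiplication by the conductor factor, they extend to $W'$ by Serre vanishing. So the $q^n$ products $f_is_m$ define sections of $(n+1)qtP$ on $W'$.

Over $\Gamma^\circ$, their matrix in $\mathrm{Fr}_*(\mathcal O_W/I_\Gamma^{[q]})$ is block triangular, with $q^c$ diagonal blocks given by the $s_m$. Their Wronskian, of level $(n+1)t$, therefore restricts to $D$ near the points over $\Gamma^\circ$. The restriction of the associated $D^*$ proves the case $j=1$. For general $j$, use the sections $f_{i_1}\boxtimes\dots\boxtimes f_{i_j}$, completed to degree $jnqt$ in each factor by sections that are non-zero on $\Gamma$, and remove the zeros of the latter from $\Gamma^\circ$. ∎

Until the end of Section 5, we assume that $\Pi$ is a torsion-free pro-$\ell$ group. This holds after passing to a cover of $X$.

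**Definition 3.4.** A *test variety of type* $(m,C_1,C_2,\dots)$ consists of a normal polarized variety $(V,P)$ of positive dimension, a set $V^\circ$, a number $\delta>0$, and a morphism $(\psi_1,\dots,\psi_m)\colon V\to X^m$. We give $V$ the induced representation to $\Pi^m$ and require:

1. The morphism is quasi-finite along $V^\circ$, and each $\psi_i(V^\circ)$ consists of generic points.
2. $V^j$ is $(C_j,\delta)$-flat along $(V^\circ)^j$ for all $j$.
3. If a curve $\gamma$ meets $V^\circ$ and $\psi_i(\gamma)$ consists of smooth large points, then $\psi_i^*K_X\cdot\gamma\le C_1\delta\,P\cdot\gamma$.

Its *defect* is $\delta\, v(V)$. An *almost flat sequence* is a sequence of test varieties of fixed type and dimension whose defects tend to zero.

A cover of a test variety is a test variety with the same type and the same $\delta$. Squares are test varieties with the same $\delta$. By Lemma 3.3, so are normalized $R$-isolated subvarieties, with $\delta=1/R$. In both cases the new type depends only on the old type and the dimension.

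**Proposition 3.5.** *If $K_X$ is not big, then an almost flat sequence exists.*

*Proof.* Let $n=\dim X$, let $L$ be very ample, and put $Q=K_X+\eta L$ for a rational $\eta>0$.

First, no smooth large point $y$ lies in the stable base locus of $Q$. Indeed, by Lemma 2.6 some cover has a Wronskian for $L$ of level less than $\eta/4$ that avoids all points over $y$. Push it down and use (W). This holds for all $\eta$. Hence $Q$ is big, and $2Q-\eta L$ and $Q-\theta K_X$ are $\mathbb Q$-effective for rational $0\le\theta\le1$.

For divisible $b$, let $M_b$ be the free part of $|bQ|$ on a model. Choose $b_0$ such that $(M_{b_0}/b_0)^n$ exceeds half the supremum of these volumes. Let $V$ be the normalized graph of $|b_0Q|$ and $V^\circ$ its set of generic points. Put
$$P=M_{b_0}+b_0\eta L,\qquad\delta=1/b_0.$$
Then $\delta^nP^n\le\operatorname{vol}(K_X+2\eta L)$. This is $O(\eta)$, as one sees by restricting to a general member of $|L|$.

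If $b_0\mid b$, then $(M_{b_0}/b_0)^{n-1}\cdot M_b/b\le2(M_{b_0}/b_0)^n$. By Siu's inequality [Laz, 2.2.15], there is an effective divisor, defined over $k_0$,
$$G_b\sim_{\mathbb Q}(2n+1)\delta P-M_b/b.$$
For $\gamma$ as in condition (3), some $|bQ|$ is free along the image of $\gamma$, and $\gamma\not\subset G_b$. This proves (3).

For (2), take a Wronskian of level $t\ge\delta$ on a cover of $V^j$ and push it to the corresponding cover of $X^j$. By (W) and the effectivity statements above, we can add effective $k_0$-divisors pulled back from the factors and obtain a divisor in the class $4b_0tQ$.

A section $s$ defining a multiple of this divisor satisfies its characteristic polynomial over $X^j$. The coefficients lie in the spaces $H^0(X,aQ)^{\otimes j}$. By integral closedness, a power of $s$ is a section of the pullback of $M_b^{\boxtimes j}$ for some divisible $b$. Adding the pullbacks of $4b_0tG_b$ gives $D^*\sim_{\mathbb Q}4(2n+1)tP$. None of these modifications meets $(V^\circ)^j$. So we may take $C_j=4(2n+1)$ for all $j$ and let $\eta\to0$. ∎

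## 4. Almost flat varieties

In this section $K_X$ is not big. We omit the index of a sequence and freely pass to subsequences. We write $a\lesssim b$ if $a/b$ is bounded, and $a\ll b$ if $a/b\to0$.

**Lemma 4.1.** *Let $V$ run through an almost flat sequence of dimension $n$, and write $v=v(V)$. Along a subsequence, one of the following holds:*

1. *$\sup_{x\in V^\circ}\mu(V,x)\lesssim v\lesssim\epsilon(V)$.*
2. *There are $R$-isolated subvarieties $\Gamma$ of positive dimension with $v(\Gamma)\ll v\ll R\le1/\delta$. In particular, the $\Gamma^\nu$ form an almost flat sequence.*

*Proof.* Suppose first that $\mu(V,x)\gg v$ for some $x\in V^\circ$. Choose $R_0$ with $v\ll R_0<\min\{\mu(V,x),1/\delta\}$. Let $\mathrm{Bs}(s)$ be the intersection of all effective $D\sim_{\mathbb Q}P$ with $\operatorname{mult}_xD\ge s$, and put $C=8nC_1$.

Choose nested components through $x$ of the $n+1$ proper closed sets $\mathrm{Bs}(R_0/C^i)$, $0\le i\le n$. Two consecutive ones agree. So some $\Gamma\ni x$ is a component of both $\mathrm{Bs}(R)$ and $\mathrm{Bs}(CR)$, with $v\ll R$ and $CR\le R_0$. Since $\sigma(x,y)\le R$ for $y\in\Gamma\cap V^\circ$, Lemma 3.2 shows that $\Gamma$ is $R$-isolated. By (B), we have $\dim\Gamma>0$ and $v(\Gamma)\ll v$.

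Otherwise $\mu(V,x)\le cv$ on $V^\circ$ for a constant $c$. Choose $t$ with $1/2<tcv<1$. Then $H^0(qtP)$ injects into $\mathcal O_x/\mathfrak m_x^{[q]}$. Divide these sections by one of them, and let $E\subset K=k(V)$ be their $K^q$-span. For $q\gg0$ we get $K^q[E]=K$ and $\dim_{K^q} E\ge c'q^n$, with a constant $c'>0$.

Kneser's theorem for arbitrary field extensions [BSZ] states that $\dim E_1E_2\ge\dim E_1+\dim E_2-\dim H$, where the field $H$ is the stabilizer of $E_1E_2$. Apply it to $E^j$ and $E$. If $E^{j+1}\ne K$, then $E^{j+2}$ is a strictly larger $H$-vector space, so
$$\dim E^{j+2}\ge\dim E^{j+1}+\dim H\ge\dim E^j+\dim E.$$
Hence $E^j=K$ for a bounded $j$. Thus $jqtP$ separates $(q-1)$-jets at a general point, and $\epsilon(V)\gtrsim1/t\gtrsim v$. ∎

From now on, **$d$ is the smallest dimension of an almost flat sequence.** The second alternative cannot occur in dimension $d$, which gives a uniform statement.

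**Corollary 4.2.** *For each type there is a constant $c$ such that every $d$-dimensional test variety $V$ of that type and of defect at most $1/c$ satisfies $v(V)\le c\,\epsilon(V)$ and $\mu(V,x)\le c\,v(V)$ for all $x\in V^\circ$.* ∎

Let $Y$ be a test variety with monodromy $\pi$, and let $U\subset\pi$ be an open subgroup containing $[\pi,\pi]$. We write $Z(Y,U)$ for the Galois cover of $Y\times Y$ given by $\{(g,g'):g^{-1}g'\in U\}$. The preimage of the diagonal is a disjoint union of copies of $Y$.

**Lemma 4.3.** *For each type there is a constant $c$ such that $\epsilon(Z(Y,U))\le c\,v(Y)$ for every $d$-dimensional $Y$ of that type and of defect at most $1/c$, and every $U$.*

*Proof.* Put $Z=Z(Y,U)$, $n=2d$ and $v=v(Y)$. Choose $t$ with $\theta/2<tv<\theta$, where $\theta$ is a small constant depending on the type. We may assume $t\ge\delta$.

Let $x\in Y^\circ$, and let $z\in Z$ be any point over $(x,x)$. It lies on a copy of $Y$ polarized by $2P$. Since $\epsilon(Y,x)\le v$, there is a curve $\gamma\ni z$ with $P\cdot\gamma\le3v\operatorname{mult}_z\gamma$. Thus $\sigma(z,y)\le3v$ along $\gamma$.

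Take a section of $qtP$ on $Z$ of order exactly $j$ at $z$, with $q/2\le j<q$. Lemma 3.2, applied with $R=j/(qt)$, shows that it has multiplicity at least $j/4n$ along $\gamma$. So its leading form has multiplicity at least $j/4n$ at a fixed tangent direction of $\gamma$. Summing over $j$, we find that the image of $H^0(Z,qtP)$ in $\mathcal O_z/\mathfrak m_z^q$ has codimension at least $c_0q^n$, where $c_0>0$ depends only on $n$. The same then holds in $\mathcal O_z/\mathfrak m_z^{[q]}$.

Suppose that $t\,\epsilon(Z)>n$. Then a Wronskian of level $t$ exists on $Z$, and it has multiplicity at least $c_0$ at *every* point over $(x,x)$. Pushing $D^*$ down gives
$$c_0\le C_2t\,\mu(Y\times Y,(x,x))\le2C_2t\,\mu(Y,x).$$
The last step follows from the Künneth formula, using bases adapted to the order of vanishing at $x$. For small $\theta$ this contradicts Corollary 4.2. Hence $\epsilon(Z)\le n/t\le 2nv/\theta$. ∎

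For a test variety $Y$, fix a countable algebraically closed field $k_1\supset k_0$ over which all its data are defined. Generic points of $Y$, of $Y\times Y$ and of their covers are taken over $k_1$.

**Theorem 4.4.** *There is a $d$-dimensional almost flat sequence whose members $Y$ have the following properties:*

1. *$\rho(Y)$ is Abelian, and $a_Y$ is surjective and generically finite.*
2. *There is a $d$-dimensional subvariety $\bar\Gamma\subset Y\times Y$ through a generic point that dominates both factors, satisfies $v(\bar\Gamma)\lesssim v(Y)$, and is contracted by $(y,y')\mapsto a_Y(y)-a_Y(y')$.*

*Proof.* An infinite pro-$\ell$ group has a quotient of order $\ell^{j^2}$ for every $j$, and this quotient has an Abelian subgroup of order at least $\ell^j$. Start with any $d$-dimensional almost flat sequence and let $j\to\infty$ slowly. We obtain Abelian covers $Y'\to Y$, given by subgroups $U\subset\pi=\rho(Y)$, such that $[\pi:U]\to\infty$ and the $Y'$ are still almost flat. The varieties $Z=Z(Y,U)$ are then almost flat as well, and
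$$\epsilon(Z)\lesssim v(Y)\ll v(Z).$$
Let $Z^\circ$ be the set of generic points.

*Step 1: a correspondence of bounded degree.* Starting from $\Gamma_0=Z$, we construct a chain of almost flat sequences, each isolated in the normalization of the previous one with a constant $R_i\gg v(Y)$. By (S), every member satisfies $\epsilon(\Gamma_i)\lesssim v(Y)$. As long as $v(\Gamma_i)\gg v(Y)$, Lemma 4.1 therefore extends the chain. It ends with a normal test variety $\Gamma$ such that $v(\Gamma)\lesssim v(Y)$. By minimality, $\dim\Gamma\ge d$.

Let a projection $\Gamma\to Y$ have image of dimension $e_1$ and general fibers of dimension $e_2$. The fibers of $Z\to Y$ are copies of $Y'$, so
$$v(\Gamma)^{e_1+e_2}\ge\epsilon(Y)^{e_1}\epsilon(Y')^{e_2}.$$
Corollary 4.2 gives $\epsilon(Y)\gtrsim v(Y)$ and $\epsilon(Y')\gg v(Y)$. Hence $e_2=0$. So $\dim\Gamma=d$, and both projections are surjective, of degree at most a constant $c_1$.

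*Step 2: the group $N=\rho(\Gamma)$ is normal in $\pi\times\pi$.* Take a general $z\in\Gamma^\circ$. Consider a subvariety of $Z$ that is smooth at $z$ and whose invariant $\mu$ at $z$ is smaller than all $R_i$. It lies in the divisors isolating $\Gamma_1$, hence in $\Gamma_1$. By induction, it lies in the image of $\Gamma$.

On the other hand, $\mu(\Gamma,z)\lesssim v(Y)$ by Corollary 4.2. So the image of $\Gamma$ is the unique largest such subvariety. This description is compatible with field automorphisms and deck transformations. Hence the image $\bar\Gamma\subset Y\times Y$ is invariant under $\mathrm{Aut}(k/k_1(\bar z))$, where $\bar z$ is the image of $z$. By Lemma 2.1, $\rho(\bar\Gamma)$ is normal, and so is $N=\rho(\bar\Gamma)\cap\rho(Z)$.

Let $N_1,N_2\subset\pi$ be the projections of $N$. They have index at most $c_1$. Put $N_0=\{g:(g,1)\in N\}$. Normality gives
$$[N_1,\pi]\subset N_0.\tag{1}$$

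*Step 3: the monodromy of $\Gamma$ in Abelian covers.* Let $\pi'\subset\pi$ be open subgroups whose index $b$ is bounded along the sequence. Put
$$N'=N\cap\{(g,g')\in\pi'\times\pi':g^{-1}g'\in[\pi',\pi']\}.$$
We claim that eventually $[N:N']\le c_2b$, with $c_2$ independent of $b$ and $\pi'$.

Let $Y''$ be the cover given by $\pi'$, and let $U'$ be open with $[\pi',\pi']\subset U'\subset U\cap\pi'$. Then $Z(Y'',U')$ covers $Z$ and induces a cover $\Gamma'\to\Gamma$. The chain of Step 1 lifts to it. Since $R_i\gg v(Y)$, inequality (S) and Lemma 4.3 give $\epsilon(\Gamma')\le c\,b^{1/d}v(Y)$, for all $U'$ simultaneously.

If $\Gamma'\to\Gamma$ has degree greater than $c_2b$, it has an intermediate cover of degree between $c_2b$ and $\ell c_2b$. Corollary 4.2 applies to that cover, and $v(\Gamma)\ge v(Y)$. So $\epsilon(\Gamma')\ge(c_2b)^{1/d}v(Y)/c'$. The constants $c$ and $c'$ depend only on the types, so this is impossible for large $c_2$. The claim follows.

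The second projection of $N'$ lies in $\pi'$, so it has index at least $b/c_1$ in $N_2$. Therefore
$$[N_0:N_0\cap[\pi',\pi']]\le c_1c_2.\tag{2}$$

*Step 4: the group $\pi$ is Abelian.* Suppose that $N_0$ is infinite. Fix $j$ with $\ell^j>c_1c_2$, and choose $M\subset N_0$ of index $\ell^j$ and normal in $\pi$. By (1), the conjugacy classes of $N_1/M$ have at most $\ell^j$ elements. As a closed subgroup of the fixed group $\Pi^m$, the group $N_1$ has a bounded number $r$ of generators. So the center of $N_1/M$ has index at most $\ell^{jr}$. Its preimage $\pi'$ has bounded index in $\pi$ and satisfies $[\pi',\pi']\subset M$. This contradicts (2).

Thus $N_0$ is finite, hence trivial. By (1), the center of $\pi$ has finite index. By Schur's theorem, $[\pi,\pi]$ is finite, hence trivial.

Finally, apply Step 3 with $\pi'=\pi$. The homomorphism $N\to\pi$, $(g,g')\mapsto g^{-1}g'$, has finite image. By Lemma 2.3, the difference map contracts $\bar\Gamma$. Since $\bar\Gamma$ passes through a generic point, $a_Y(Y)-a_Y(Y)$ has dimension at most $d$. But $a_Y$ is generically finite by largeness. So $a_Y(Y)$ is a translate of an Abelian subvariety, and it equals $A_Y$. ∎

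## 5. Varieties that are not of general type

**Theorem 5.1.** *If $K_X$ is not big, then some cover of $X$ has an Abelian fibration with positive-dimensional fibers.*

*Proof.* Take $Y$ far out in the sequence of Theorem 4.4, with $a=a_Y\colon Y\to A$. Let $\psi\colon Y\to X$ be a non-constant coordinate and let $N\subset\Pi$ be its monodromy, which is Abelian. By Lemma 2.1, after lifting $\psi$ to a cover of $X$, we may assume that $N$ is normal and $\Pi/N$ is torsion-free.

Let $X\dashrightarrow T$ be the fibration of Lemma 2.2 for $\Pi/N$. Then $\psi(Y)$ lies in the fiber over a generic point $t$. Let $F$ be the normalization of this reduced fiber. It is defined over $k_2=\overline{k_0(t)}\subset k_1$, and $\rho(F)=N$. Thus $b=a_F\colon F\to A_F$ is generically finite. The map $\psi$ lifts to $F$ and induces a homomorphism $A\to A_F$ with image $B_1\ne0$.

The variety $\psi(Y)$ contains a $k_2$-generic point of $F$, and $B_1$ is defined over $k_2$. Hence $b(F)$ is stable under $B_1$, and $\psi(Y)$ is the fiber over a generic point of the Stein factorization of $F\to b(F)/B_1$.

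Let $\Sigma_F\subset F$ be the union of the positive-dimensional components of fibers of $b$ and the preimage of $\operatorname{Sing}X$. By Lemmas 2.2 and 2.3, the points outside $\Sigma_F$ map to smooth large points of $X$. The set $b(\Sigma_F)$ has codimension at least two in $b(F)$, and hence in a generic $B_1$-orbit. So its preimage $\Sigma\subset A$ has codimension at least two.

By Theorem 2.4(1) and (2), the linear system $|K_X|_F|$ is non-empty.

*Claim. Let $D\in|K_X|_F|$ be defined over $k_2$. If $G$ is a component of $D$ that is not $b$-exceptional, then $b(G)$ is stable under $B_1$.*

Suppose not. Then $G$ dominates $b(F)/B_1$, so it meets $\psi(Y)\setminus\Sigma_F$ in a divisor. The $\psi$-preimage of a point of this divisor is a union of connected components of a fiber of $b\psi$. By going-down for the Stein factorization of $a$, its image in $A$ contains a component of a fiber of $A\to B_1$. Hence there is a prime divisor $G_Y\subset\psi^{-1}(G)$ such that $a(G_Y)$ is a divisor.

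Let $p_1,p_2\colon\bar\Gamma^\nu\to Y$ be the projections. Then $ap_1-ap_2$ is a generic point $s\in A$. Choose a prime divisor $G'$ with $p_1(G')=G_Y$. The variety $p_2(G')$ maps onto $a(G_Y)-s$, so it is a divisor through a generic point of $Y$.

Let $\gamma$ be the pullback under $p_2$ of a very general complete intersection curve, scaled to have class $p_2^*P^{d-1}$. The set $a^{-1}(\Sigma-s)$ has codimension at least two because $s$ is generic. So $\psi p_1(\gamma)$ avoids $\Sigma_F$. Definition 3.4(3) now gives
$$\epsilon(Y)^{d-1}\le G'\cdot p_2^*P^{d-1}\le(\psi p_1)^*K_X\cdot\gamma\le C_1\delta\,v(\bar\Gamma)^d.$$
The left side is $\gtrsim v(Y)^{d-1}$ and the right side is $\lesssim\delta\, v(Y)^d$. This contradicts $\delta\, v(Y)\to0$ and proves the claim.

Let $B\subset A_F$ be the largest Abelian subvariety stabilizing $b(F)$ and all the $b(G)$ in the claim. It contains $B_1$ and is canonically defined. So the Stein factorization of $F\to b(F)/B$ is Galois invariant over $k_0(T)$. As in Lemma 2.5, it descends by a norm to an almost proper fibration $X\dashrightarrow S$.

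Its normalized fiber $W$ over a generic point maps generically finitely onto a generic $B$-orbit. Each component of $b(D)$ either misses this orbit or meets it in codimension at least two. Hence $K_X|_W\sim D|_W$ is exceptional, and Lemma 2.5 applies. ∎

## 6. Abelian fibrations

Let $f\colon X\dashrightarrow S$ be an Abelian fibration. Its generic fiber is birational to a torsor $T$ under an Abelian variety $B$ over $K=k(S)$. By purity, $\rho$ is defined on $\pi_1(T)$, and covers of $X$ again have Abelian fibrations. The monodromy $N$ of $T_{\bar K}$ is Abelian and normal in $\Pi$. After passing to a cover, $N$ and $\Pi/N$ are torsion-free.

**Lemma 6.1.** *If $N$ and $\Pi/N$ are torsion-free, then some model of $S$ has a generically large representation to a compact $\ell$-adic Lie group.*

*Proof.* The class of $T$ has finite order $m$, so there is a morphism $T\to B$ compatible with multiplication by $m$. It identifies $\pi_1(B)$ with the pushout of $\pi_1(T)$ along multiplication by $m$ on $\pi_1(B_{\bar K})$. Hence $\pi_1(B)$ maps to
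$$\Pi_m=(N\rtimes\Pi)/\{(g^{-m},g):g\in N\}.$$
This is a torsion-free extension of $\Pi/N$ by $N$, and it contains $\Pi$. The origin of $B$ gives $\rho_S\colon\mathrm{Gal}_K\to\Pi_m$.

Choose a point of $T$ over the origin and lift it to the graph of $T\dashrightarrow X$. After changing the model of $S$, we obtain a finite surjection $S'\to S$ of normal varieties and a morphism $S'\to X$ such that $\rho_S$ and $\rho$ agree on $S'$. So all inertia groups over $S$ have finite, hence trivial, image. Thus $\rho_S$ factors through $\pi_1(S)$.

Suppose that a curve $\gamma\subset S'$ through a very general point has finite monodromy. The family of fibers over $\gamma$ has a normal projective model $W$ that is generically finite over a subvariety of $X$ through large points. Its monodromy is $N$, so $a_W$ is generically finite. But $a_W$ is constant along the chosen section of $T$ over $\gamma$. Up to translation, it therefore induces a homomorphism $B_{k(\gamma)}\to A_W\otimes k(\gamma)$. The image is an Abelian subvariety, hence is defined over $k$. So $\dim a_W(W)<\dim W$, a contradiction. ∎

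We also need the following standard form of the canonical bundle formula.

**Lemma 6.2.** *There are arbitrarily high models on which $f\colon X\to S$ is equidimensional, together with a finite surjection $\tau\colon S'\to S$ and a semiample line bundle $\lambda$ on $S'$, such that*
$$\kappa(X)\ge\kappa(S',\tau^*K_S+\lambda).$$
*If $\lambda$ is torsion, then $B$ is isotrivial. If $B$ is constant, then a constant invariant top form on $B$ defines a regular section of $K_X-f^*K_S$.*

*Proof.* By Gabber's lemma [Del] and flattening, we can arrange that $f$ is equidimensional and that, over a normal $S'$ finite over $S$, the torsor is trivial and $B$ extends to a semi-Abelian scheme. Let $\lambda$ be its determinant Hodge bundle. It is semiample, and it is torsion only if $B$ is isotrivial [MB2, IX and XI].

Let $X'$ be the normalized base change of $X$. It suffices to show that a local generator $\alpha$ of $\lambda$ is a regular section of the pullback of $K_X-f^*K_S$ along every prime divisor of $X'$. For horizontal divisors, this holds because $T$ is smooth and proper.

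For vertical divisors, localize so that $S$ and $S'$ are spectra of discrete valuation rings. Regularity can be checked after a further finite base change. By the reduced fiber theorem [Sta, Tag 09IL], we may assume that $X'\to S'$ is smooth at the generic points of the special fiber. There $X'$ maps to the Néron model, so $\alpha$ is regular in $\omega_{X'/S'}$. By duality for the normalization, this sheaf is contained in the pullback of $\omega_{X/S}$ at these points. ∎

## 7. Proof of Theorem 1.1

We first treat the case $\kappa(X)\le0$.

**Theorem 7.1.** *If $\kappa(X)\le0$, then $\Pi$ is virtually Abelian. For every cover $X'$ with torsion-free Abelian monodromy, the Stein factorization of $a_{X'}$ is a birational morphism onto an Abelian variety. In particular, $\kappa(X)=0$.*

*Proof.* It suffices to find a separable, generically finite, dominant rational map from an Abelian variety to $X$. Indeed, $\Pi$ is then virtually Abelian, and there is such a map $A'\dashrightarrow X'$. Its composite with $a_{X'}$ is an isogeny up to translation. So $k(A')/k(X')$ is normal and separable, and its Galois group $G$ consists of translations. The Stein factorization of $a_{X'}$ is then $X'\to A'/G$.

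We argue by induction on $\dim X>0$, and we may replace $X$ by models and finite étale covers. Theorem 5.1 and Lemma 6.1 give an Abelian fibration $f\colon X\to S$ with $\dim S<\dim X$, where $S$ has a generically large representation. By induction, $\kappa(S)\ge0$ on every model. Lemma 6.2 then shows that $B$ is isotrivial and that $\kappa(S)=0$ on a suitable model.

Thus $B$ is a twist of an Abelian variety $B_0$ over $k$ by a finite group $\Phi\subset\mathrm{Aut}(B_0)$. In particular, the centralizer of $N$ in $\Pi$ is open. Pass to the corresponding cover, to which the previous paragraph also applies. Now $\Phi$ acts trivially on $N$, so $(\varphi-1)B_0$ has finite monodromy for every $\varphi\in\Phi$. Largeness forces $\Phi=1$, so $B$ is constant. By induction, after an étale base change, $S$ has a birational morphism onto an Abelian variety $A$.

The morphism $T\to B$ of Lemma 6.1 gives a generically finite map $X\dashrightarrow B_0\times A$. Let $X_0$ be the normalization of $B_0\times A$ in $k(X)$. The action of $B_0$ extends to $X_0$. The fibers of $f_0\colon X_0\to A$ are connected and finite over $B_0$, so each is a single orbit. Hence every invariant closed subset of $X_0$ is a preimage from $A$. In particular, $\operatorname{Sing}X_0$ lies over a subset of codimension at least two.

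Let $\alpha$ and $\beta$ be non-zero invariant top forms on $B_0$ and $A$. The form $\omega=\alpha\wedge f^*\beta$ is $B_0$-invariant, so $\operatorname{div}_{X_0}\omega=f_0^*R$ for a $\mathbb Q$-divisor $R$ on $A$. Apply Lemma 6.2 to a model $X$ dominating $X_0$. We obtain
$$\operatorname{div}_X\omega\ge f^*\operatorname{div}_S\beta\ge0,$$
and so $R\ge0$.

Let $E\subset X$ be a prime divisor over $\operatorname{Supp}R$. Then $f(E)$ is a divisor. If it is exceptional over $A$, it occurs in $\operatorname{div}_S\beta$. Otherwise the generic point of $E$ maps to a smooth point of $X_0$ at which $\omega$ vanishes. In both cases $E$ occurs in $\operatorname{div}_X\omega$. Therefore $\kappa(A,R)\le\kappa(X)\le0$, which forces $R=0$. So $K_{X_0}\sim0$, and $X_0$ is an Abelian variety by Theorem 2.4(3). ∎

*Proof of Theorem 1.1.* Theorem 7.1 gives $\kappa(X)\ge0$. Suppose that $\rho$ is trivial modulo $2\ell$. The matrix logarithm shows that $\Pi$ is torsion-free and that its virtually Abelian subgroups are Abelian.

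Let $f\colon X_1\to S$ resolve the Iitaka fibration. Pluricanonical forms on its generic fiber extend to $X_1$ after a twist from $S$, and then push forward to pluricanonical forms on $X$. So the generic fiber has Kodaira dimension at most zero. Let $W$ be the normalized reduced fiber over a generic point, and write $K_{X_1}|_W\sim K_W+E$ as in Theorem 2.4(1). Then
$$\kappa(W)\le\kappa(W,K_W+E)\le0.$$
By Theorem 7.1, $\rho(W)$ is Abelian and $a_W$ induces a birational morphism onto an Abelian variety. Hence $K_W$ is represented by an effective exceptional divisor containing all exceptional prime divisors. A non-zero effective divisor on an Abelian variety has positive Iitaka dimension, so $E$ is exceptional too. We conclude by Lemma 2.5. ∎

*Proof of the corollaries.* For Corollary 1.2, one direction is Theorem 1.1. For the other, take $\ell\ne p$, embed the Tate module in the diagonal matrices congruent to $1$ modulo $2\ell$, and induce from the cover if necessary.

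For the remaining corollaries, pass to the cover of Theorem 1.1 and keep the notation of its proof. Let $X$ be smooth and $L$ ample. As $K_{X_1}|_W$ is exceptional, the direct images on $S$ of $mK_X+L$ have bounded rank. A non-zero section vanishes to order $O(m)$ at a generic point of $X$. So it is determined by a jet of order $O(m)$ at a generic point of $S$. Thus $h^0(mK_X+L)=O(m^{\dim S})$, which is Corollary 1.3.

If $X$ is not of general type, then $\rho(W)$ is an infinite Abelian normal subgroup of $\Pi$. This is impossible when the Zariski closure is semisimple, which proves Corollary 1.4. ∎

## 8. Examples

We end with two examples showing that the conclusion of Theorem 1.1 cannot be strengthened in the obvious ways.

**Example 8.1.** The congruence cannot be omitted. Let $p\ne2$ and let $X=(E_1\times E_2)/(\mathbb Z/2\mathbb Z)$ be a bielliptic surface. By Corollary 1.2, it has a generically large representation. It has $\kappa(X)=0$, but it is not birational to an Abelian surface.

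**Example 8.2.** Over $\mathbb C$, Kollár [Kol, Conjecture 4.18] predicted that an étale cover of $X$ is birational to a smooth family of Abelian varieties over a base of general type. This is false for every $p$.

Let $E$ be a supersingular elliptic curve and let $(E^2\times\mathbb P^1)/\mathcal H\to\mathbb P^1$ be the Moret-Bailly family [MB1], where $\mathcal H$ is the family of subgroups $\alpha_p\subset E^2$. Its Hodge bundle has degree $p-1$. Let $X\to E'$ be its pullback to an elliptic curve $E'$ along a finite map to $\mathbb P^1$.

Then $X$ is finite over $(E^2)^{(p)}\times E'$, so it has a generically large representation. Its canonical bundle is the pullback of an ample line bundle on $E'$. Since $X\to E'$ is smooth, the Iitaka fibration of every étale cover of $X$ has an elliptic curve as its base.

## References

[Bau] J. Baudin, *Generic vanishing theory in positive characteristic*, arXiv:2507.00771.

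[BM] J. Baudin, G. Martin, *Enriques' characterization of Abelian surfaces in positive characteristic*, arXiv:2605.20010.

[BSZ] C. Bachoc, O. Serra, G. Zémor, *Revisiting Kneser's theorem for field extensions*, Combinatorica 38 (2018).

[Cam] F. Campana, *Remarques sur le revêtement universel des variétés kählériennes compactes*, Bull. Soc. Math. France 122 (1994).

[CCE] F. Campana, B. Claudon, P. Eyssidieux, *Représentations linéaires des groupes kählériens: factorisations et conjecture de Shafarevich linéaire*, Compos. Math. 151 (2015).

[CDY] B. Cadorel, Y. Deng, K. Yamanoi, *Hyperbolicity and fundamental groups of complex quasi-projective varieties*, arXiv:2212.12225.

[CH] J. A. Chen, C. D. Hacon, *Characterization of abelian varieties*, Invent. Math. 143 (2001).

[CWZ] J. Chen, C. Wang, L. Zhang, *Effective nonvanishing of K-trivial regular surfaces over imperfect fields*, arXiv:2610.09542.

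[DD] G. Di Cerbo, L. F. Di Cerbo, *On Seshadri constants of varieties with large fundamental group*, arXiv:1411.1033.

[DDMS] J. Dixon, M. du Sautoy, A. Mann, D. Segal, *Analytic pro-p groups*, 2nd ed., Cambridge, 1999.

[Del] P. Deligne, *Le lemme de Gabber*, Astérisque 127 (1985).

[EKL] L. Ein, O. Küchle, R. Lazarsfeld, *Local positivity of ample line bundles*, J. Differential Geom. 42 (1995).

[EP] S. Ejiri, Zs. Patakfalvi, *The Demailly–Peternell–Schneider conjecture is true in positive characteristic*, preprint, 2023.

[HPZ] C. D. Hacon, Zs. Patakfalvi, L. Zhang, *Birational characterization of Abelian varieties and ordinary Abelian varieties in characteristic p > 0*, Duke Math. J. 168 (2019).

[JW] L. Ji, J. Waldron, *Structure of geometrically non-reduced varieties*, arXiv:1909.04014.

[Kaw] Y. Kawamata, *Characterization of abelian varieties*, Compositio Math. 43 (1981).

[Kol] J. Kollár, *Shafarevich maps and automorphic forms*, Princeton, 1995.

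[Laz] R. Lazarsfeld, *Positivity in algebraic geometry I*, Springer, 2004.

[LS] B. Laurent, S. Schröer, *Para-abelian varieties and Albanese maps*, Bull. Braz. Math. Soc. 55 (2024).

[MB1] L. Moret-Bailly, *Familles de courbes et de variétés abéliennes sur $\mathbb P^1$*, Astérisque 86 (1981).

[MB2] L. Moret-Bailly, *Pinceaux de variétés abéliennes*, Astérisque 129 (1985).

[MS] M. Mustaţă, K. Schwede, *A Frobenius variant of Seshadri constants*, Math. Ann. 358 (2014).

[OAI] OpenAI, *Log abundance in characteristic zero*, preprint, 2026, github.com/openai/math.

[Sta] *The Stacks Project*.

[Tan] H. Tanaka, *Behavior of canonical divisors under purely inseparable base changes*, arXiv:1502.01381.

[Zuo] K. Zuo, *Kodaira dimension and Chern hyperbolicity of the Shafarevich maps for representations of $\pi_1$ of compact Kähler manifolds*, J. Reine Angew. Math. 472 (1996).
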